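\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\dmu}{\,\mathrm{d}\mu}

\begin{document}
\title{The number of closed ideals of operators on $C(K)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an infinite compact metrizable space. We prove that the algebra $\B(C(K))$ has either exactly three closed ideals, which happens when $C(K)$ is isomorphic to $c_0$, or exactly $2^{\cont}$ of them. The decisive case is the ordinal interval $[0,\omega^\omega]$.\smallskip

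We also show that, for every non-scattered compact space $K$, there are $2^{\cont}$ closed ideals of $\B(C(K))$ consisting of weakly compact operators. This applies to $\ell_\infty$. The algebra $\B(L_1)$ has $2^{\cont}$ closed ideals below the weakly compact operators and another $2^{\cont}$ above the Dunford--Pettis operators. For $C[0,1]$, $\ell_\infty$ and $L_1$, the best earlier lower bound known to us is the continuum, due to Johnson, Pisier and Schechtman. Together with the theorem of Johnson and Schechtman on $L_p$, our results determine the number of closed ideals for every separable classical Banach space.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The purpose of this paper is to count the closed two-sided ideals of $\B(C(K))$, the Banach algebra of bounded operators on the space of continuous functions on a compact Hausdorff space $K$. We write $\cont$ for the cardinality of the continuum. If $X$ is separable, then $\B(X)$ has at most $\cont$ elements, so it has at most $2^{\cont}$ closed ideals.\medskip

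A theorem of Pe\l czy\'nski \cite{pel:65} says that an operator on $C(K)$ is weakly compact precisely when it sends bounded, disjointly supported sequences to null sequences. The partial sums of such a sequence form a chain of functions, each extending its predecessor. By considering uncountable chains, Hart, Kania and Kochanek \cite{hkk:14} arrived at the \emph{Bishop property} of operators, which defines a closed left ideal of $\B(C(K))$. Kania and Smith \cite{ks:15} studied this property with the ideal structure of $\B(C(K))$ in view. They showed that the left ideal need not be two-sided. Moreover, when $K$ is metrizable it is the whole algebra. We vary Pe\l czy\'nski's condition in another direction: we let the supports overlap at most $k$ times, and measure what an operator does to sums of $h$ terms. The resulting quantities are isomorphic in nature, and they produce two-sided ideals in abundance.\medskip

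Let us recall what is known. The algebras $\B(c_0)$ and $\B(\ell_p)$, $1\leqslant p<\infty$, have three closed ideals: $\{0\}$, the compact operators and the whole algebra \cite{gmf:67}. The corresponding questions about function spaces go back to Pietsch's book \cite{pietsch:78}. Johnson and Schechtman \cite{js:21} proved that $\B(L_p)$ has $2^{\cont}$ closed ideals if $1<p<\infty$ and $p\neq2$, and Freeman, Schlumprecht and Zs\'ak \cite{fsz:21} did the same for spaces such as $\ell_p\oplus\ell_q$, where $1<p<q<\infty$. For $L_1=L_1[0,1]$, $C[0,1]$ and $\ell_\infty$, Johnson, Pisier and Schechtman \cite{jps:20} constructed a continuum of closed ideals. To the best of our knowledge, it has remained open whether any of these three algebras has more.\medskip

The construction in \cite{jps:20} uses non-compact weakly compact operators, and there are none on $C(K)$ if $K$ is countable. In that case, closed ideals arise from factorization through smaller ordinal intervals and from the Szlenk index \cite{brooker:12,kl:12}, but for a fixed $K$ these sources supply only countably many. Our first theorem settles the count for all metrizable $K$. As usual, $K^{(\alpha)}$ denotes the Cantor--Bendixson derivative of order $\alpha$.

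\begin{thm}\label{main1}
Let $K$ be an infinite compact metrizable space. If $K^{(\omega)}$ is empty, then $C(K)$ is isomorphic to $c_0$ and $\B(C(K))$ has exactly three closed ideals. Otherwise, $\B(C(K))$ has exactly $2^{\cont}$ closed ideals, and $2^{\cont}$ of them contain every operator that factors through $c_0$.
\end{thm}

The first assertion is classical \cite{bp:60,gmf:67}, and the second is what we prove. The ideals that it provides lie above the weakly compact operators or are incomparable with them. The next theorem concerns the ideals below, and it needs no metrizability.

\begin{thm}\label{main2}
If a Banach space $X$ contains an isomorphic copy of $C[0,1]$, then $\B(X)$ has at least $2^{\cont}$ closed ideals that consist of weakly compact operators. This is so for $X=\ell_\infty$ and, more generally, for $X=C(K)$ whenever $K$ is not scattered.
\end{thm}

If $K$ is scattered, then $C(K)^*=\ell_1(K)$ has the Schur property and every weakly compact operator on $C(K)$ is compact. Hence the condition on $K$ in Theorem \ref{main2} is also necessary.\medskip

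The same method applies to $L_1$. Recall that an operator is \emph{Dunford--Pettis} if it maps weakly null sequences to norm null sequences. On $L_1$, these include all weakly compact operators and all operators that factor through $\ell_1$.

\begin{thm}\label{main3}
The algebra $\B(L_1)$ has exactly $2^{\cont}$ closed ideals. Of these, $2^{\cont}$ consist of weakly compact operators, and $2^{\cont}$ contain all Dunford--Pettis operators.
\end{thm}

An infinite-dimensional separable space $L_p(\mu)$, $1\leqslant p<\infty$, is isomorphic to $\ell_p$ or to $L_p$. Thus Theorems \ref{main1} and \ref{main3}, together with \cite{gmf:67} and \cite{js:21}, complete the count for the separable classical spaces.

\begin{cor}\label{classical}
Let $X$ be an infinite-dimensional separable Banach space of the form $C(K)$ or $L_p(\mu)$, where $1\leqslant p<\infty$. Then $\B(X)$ has exactly three closed ideals if $X$ is isomorphic to $c_0$ or to some $\ell_p$, and exactly $2^{\cont}$ closed ideals otherwise.
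\end{cor}

In each proof we assemble an operator from a rapidly growing sequence of pieces, and show that a piece cannot be recovered from the others. This general plan is that of \cite{js:21,fsz:21}. The work lies in finding pieces for which the larger ones do not reproduce the smaller ones. Further borrowed ideas are acknowledged where they are used.\medskip

Section \ref{main1proof} contains the proof of Theorem \ref{main1}. Theorems \ref{main2} and \ref{main3} are proved in Section \ref{lone}. In Section \ref{further} we treat Corson compact spaces and record what is left open.

\section{The proof of Theorem \ref{main1}}\label{main1proof}

We begin with some conventions. Scalars are real, although only cosmetic changes are needed in the complex case. We write $\N=\{1,2,\dots\}$. By a \emph{closed operator ideal} we mean a class of operators between Banach spaces that meets each space $\B(X,Y)$ in a closed linear subspace, and is stable under composition with bounded operators on either side. Two operators that factor through each other belong to the same closed operator ideals. All of our counting rests on the following observation.

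\begin{lem}\label{count}
Let $X$ be a Banach space. Suppose that we have an operator $T_B\in\B(X)$ for each $B\subseteq\N$, and a closed ideal $\mathscr{I}_\U$ of $\B(X)$ for each free ultrafilter $\U$ on $\N$, such that
\[
T_B\in\mathscr{I}_\U\quad\text{if and only if}\quad B\notin\U.
\]
Then the $\mathscr{I}_\U$ form a family of $2^{\cont}$ pairwise incomparable closed ideals.
\end{lem}

\begin{proof}
There are $2^{\cont}$ free ultrafilters on $\N$. If $\U\neq\mathcal{V}$, take $B\in\mathcal{V}\setminus\U$. Then $T_B$ belongs to $\mathscr{I}_\U$ but not to $\mathscr{I}_{\mathcal{V}}$.
\end{proof}

Now we introduce the quantities mentioned in Section \ref{intro}. They are related to the asymptotic upper estimates used in the study of the Szlenk index (\emph{cf.} \cite{causey:18}). The additional constraint on sums is what makes them continuous in the operator norm, uniformly in $h$ and $k$.

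\begin{defn}\label{seminorm}
Let $h,k\in\N$. A sequence $(x_a)_{a=1}^\infty$ in a Banach space $X$ is \emph{$k$-admissible} if $\n{x_a}\leqslant1$ for all $a$, and
\[
\sum_{a=1}^\infty|x^*(x_a)|\;\leqslant\;k\n{x^*}\qquad(x^*\in X^*).
\]
Given an operator $T\colon X\to Y$, we set
\[
q_{h,k}(T)\;=\;\sup_{(x_a)}\;\inf_{M}\;\sup_{H\subseteq M,\ |H|=h}\;\frac1k\bigg\|\sum_{a\in H}Tx_a\bigg\|,
\]
where $(x_a)$ runs over the $k$-admissible sequences in $X$, and $M$ over the infinite subsets of $\N$.
\end{defn}

Admissible sequences are weakly null. A sequence in the unit ball of $C(K)$ is $k$-admissible if $\sum_a|f_a|\leqslant k$ pointwise.

\begin{prop}\label{qprops}
The following statements hold.
\begin{enumerate}
\item[(i)] The function $q_{h,k}$ is a seminorm on each space $\B(X,Y)$, and $q_{h,k}(T)\leqslant\n{T}$.
\item[(ii)] We have $q_{h,k}(VTU)\leqslant\n{V}q_{h,k}(T)\n{U}$ whenever the composition is defined.
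\item[(iii)] The identity operator on $c_0$ satisfies $q_{h,k}(I_{c_0})\leqslant1/k$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Homogeneity is clear. Finite sums of distinct terms of a $k$-admissible sequence have norm at most $k$, so $q_{h,k}(T)\leqslant\n{T}$. For subadditivity, take operators $S$ and $T$, a $k$-admissible sequence $(x_a)$ and $\varepsilon>0$. Choose $M_1$ on which the inner supremum for $S$ is less than $q_{h,k}(S)+\varepsilon$. The subsequence indexed by $M_1$ is $k$-admissible, so there is an infinite set $M_2\subseteq M_1$ on which the inner supremum for $T$ is less than $q_{h,k}(T)+\varepsilon$. On $M_2$, the inner supremum for $S+T$ is less than $q_{h,k}(S)+q_{h,k}(T)+2\varepsilon$.\smallskip

(ii) An operator of norm at most one maps $k$-admissible sequences to $k$-admissible sequences.\smallskip

(iii) Given $\varepsilon>0$, a weakly null sequence in the unit ball of $c_0$ has a subsequence whose terms lie within $\varepsilon$ of disjointly supported vectors of the unit ball. Any $h$ of these terms have a sum of norm at most $1+h\varepsilon$.
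\end{proof}

Next we describe the pieces from which our operators are built. For $k\in\N$, let
\[
\K_k\;=\;\{F\subseteq\N : |F|\leqslant k\},
\]
with the topology inherited from $\{0,1\}^{\N}$. This is a countable compact space, and $\K_k^{(k)}=\{\varnothing\}$. For $a\in\N$, let $e_a$ be the continuous function with $e_a(F)=1$ if $a\in F$, and $e_a(F)=0$ otherwise.\medskip

Let $n,k\in\N$. We cut each $F\in\K_{nk}$ into consecutive parts $F_1,\dots,F_n$, where $F_1$ consists of the first $k$ elements of $F$, $F_2$ of the next $k$, and so on. The later parts may be short or empty. Formally,
\[
F_i\;=\;\{a\in F : (i-1)k<|F\cap[1,a]|\leqslant ik\}.
\]
Whether $a\in F_i$ depends only on $F\cap[1,a]$, so $F\mapsto F_i$ is a continuous map from $\K_{nk}$ to $\K_k$. Hence
\[
(A_{n,k}f)(F)\;=\;\frac1n\sum_{i=1}^nf(F_i)
\]
defines an operator $A_{n,k}\colon C(\K_k)\to C(\K_{nk})$ of norm one. Operators on ordinal intervals that move different portions of a measure at different times appear, for another purpose, in the work of Alspach \cite{alspach:81}.

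\begin{lem}\label{pieces}
Let $n,k\in\N$.
\begin{enumerate}
\item[(i)] The sequence $(e_a)$ is $k$-admissible in $C(\K_k)$. If $H\subseteq\N$ and $|H|=nk$, then $\n{\sum_{a\in H}A_{n,k}e_a}=k$.
\item[(ii)] Let $I_1,\dots,I_h$ be pairwise disjoint intervals of $\N$. Suppose that $g_1,\dots,g_h\in C(\K_k)$ have norm at most $c$, and that $g_t(F)=0$ whenever $F\cap I_t$ is empty. Then
\[
\bigg\|\sum_{t=1}^hA_{n,k}g_t\bigg\|\;\leqslant\;c\,\min\Big\{k,\;1+\frac hn\Big\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\sum_ae_a(F)=|F|\leqslant k$ on $\K_k$. For $F\in\K_{nk}$, the value of $\sum_{a\in H}A_{n,k}e_a$ at $F$ is $|F\cap H|/n$. This is at most $k$, with equality when $F=H$.\smallskip

(ii) Fix $F\in\K_{nk}$. The value of the sum at $F$ is $\frac1n\sum_{i,t}g_t(F_i)$, and only those pairs $(i,t)$ for which $F_i$ meets $I_t$ contribute. To such a pair we assign the number $a=\min(F_i\cap I_t)$. Distinct pairs give distinct elements of $F$, so there are at most $nk$ pairs. If $a\neq\min F_i$, then the predecessor of $a$ in $F$ belongs to $F_i$, and hence not to $I_t$. Since $I_t$ is an interval, this gives $a=\min(F\cap I_t)$. So there are also at most $n+h$ pairs.
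\end{proof}

Thus $A_{n,k}$ behaves like the identity on $c_0$ as long as we add at most $n$ terms, while on sums of $nk$ terms it loses nothing at all. We exploit this by making the ranges $[n,nk]$ of different pieces consecutive. Set
\[
k_m=m!,\qquad n_1=1,\qquad h_m=n_mk_m,\qquad n_{m+1}=h_m\qquad(m\in\N),
\]
and
\[
E\;=\;\bigg(\bigoplus_{m=1}^\infty C(\K_{k_m})\bigg)_{c_0},\qquad
E'\;=\;\bigg(\bigoplus_{m=1}^\infty C(\K_{h_m})\bigg)_{c_0}.
\]
For $B\subseteq\N$, let $T_B\colon E\to E'$ be the diagonal operator that acts as $A_{n_m,k_m}$ on the $m^{\rm th}$ summand if $m\in B$, and as zero otherwise. We abbreviate $q_{h_j,k_j}$ to $q_j$.

\begin{prop}\label{detect}
If $j\in B$, then $q_j(T_B)=1$. If $j\notin B$, then $q_j(T_B)\leqslant4/j$.
\end{prop}

\begin{proof}
The first assertion follows from $\n{T_B}\leqslant1$ and Lemma \ref{pieces} (i), applied in the $j^{\rm th}$ summand.\medskip

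Suppose that $j\notin B$. For $f=(f_m)\in E$ and an integer $r\geqslant0$, define $P_rf\in E$ by
\[
(P_rf)_m(F)\;=\;\begin{cases}f_m(F\cap[1,r])&\text{if }m\leqslant r,\\0&\text{if }m>r.\end{cases}
\]
Each $P_r$ has finite rank, and $P_rf\to f$ as $r\to\infty$, by the uniform continuity of the functions $f_m$.\medskip

Let $(x_a)$ be a $k_j$-admissible sequence in $E$, and let $\varepsilon>0$. As the sequence is weakly null, we can choose $a_1<a_2<\dots$ and $0=r_0<r_1<r_2<\dots$ alternately, so that
\[
\n{P_{r_{t-1}}x_{a_t}}<\varepsilon/2\quad\text{and}\quad\n{x_{a_t}-P_{r_t}x_{a_t}}<\varepsilon/2\qquad(t\in\N).
\]
Put $g_t=(P_{r_t}-P_{r_{t-1}})x_{a_t}$ and $I_t=(r_{t-1},r_t]$. Then $\n{g_t-x_{a_t}}<\varepsilon$ and $\n{g_t}\leqslant1+\varepsilon$.\medskip

Fix $m$ and consider the $m^{\rm th}$ component $g_{t,m}$ of $g_t$. It is zero if $m>r_t$. If $m\leqslant r_{t-1}$, then it vanishes at every $F$ that misses $I_t$. So $g_{t,m}$ satisfies the hypothesis of Lemma \ref{pieces} (ii), except possibly for the single index $t$ such that $m\in I_t$. Consequently, for any set $H$ of $h_j$ indices,
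\[
\bigg\|\sum_{t\in H}A_{n_m,k_m}g_{t,m}\bigg\|\;\leqslant\;(1+\varepsilon)\bigg(1+\min\Big\{k_m,\;1+\frac{h_j}{n_m}\Big\}\bigg).
\]
If $m<j$, the minimum is at most $(j-1)!$. If $m>j$, it is at most $2$, because $n_m\geqslant h_j$. Since $j\notin B$, we obtain
\[
\bigg\|\sum_{t\in H}T_Bx_{a_t}\bigg\|\;\leqslant\;h_j\varepsilon+(1+\varepsilon)\big(3+(j-1)!\big).
\]
Take $M=\{a_1,a_2,\dots\}$ in Definition \ref{seminorm} and let $\varepsilon\to0$. This gives
\[
q_j(T_B)\;\leqslant\;\frac{3+(j-1)!}{j!}\;\leqslant\;\frac4j.\qedhere
\]
\end{proof}

\begin{thm}\label{general}
Suppose that a Banach space $X$ has a complemented subspace isomorphic to $C[0,\omega^\omega]$. Then $\B(X)$ has $2^{\cont}$ pairwise incomparable closed ideals, each containing all operators that factor through $c_0$. This applies to $X=C(K)$ whenever the compact space $K$ contains a homeomorphic copy of $[0,\omega^\omega]$.
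\end{thm}

\begin{proof}
Given a free ultrafilter $\U$ on $\N$, let $\mathscr{I}_\U$ be the class of all operators $T$ such that $\lim_{j\to\U}q_j(T)=0$. By Proposition \ref{qprops}, this is a closed operator ideal which contains the identity on $c_0$. By Proposition \ref{detect}, it contains $T_B$ if and only if $B\notin\U$.\medskip

The one-point compactification of the disjoint union of the spaces $\K_{k_m}$ is countable, and its derivative of order $\omega$ is a singleton. By the Mazurkiewicz--Sierpi\'nski theorem (see \cite{semadeni:71}), it is homeomorphic to $[0,\omega^\omega]$. Hence $E$ is isometric to a hyperplane of $C[0,\omega^\omega]$, and the same is true of $E'$. It follows that there are operators $\iota\colon E\to X$ and $\iota'\colon E'\to X$ having left inverses $P$ and $P'$, respectively. The operators $T_B$ and $\iota'T_BP\in\B(X)$ factor through each other. So Lemma \ref{count} applies to the operators $\iota'T_BP$ and the ideals $\mathscr{I}_\U\cap\B(X)$.\medskip

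Finally, if $L$ is a closed metrizable subspace of a compact space $K$, then there is a bounded linear extension operator from $C(L)$ to $C(K)$. This is the Borsuk--Dugundji theorem, in the form given in \cite{pel:68}. Therefore $C(L)$ is isomorphic to a complemented subspace of $C(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $K^{(\omega)}$ is empty, then $K$ is countable and of finite height. Thus $C(K)$ is isomorphic to $c_0$ by \cite{bp:60}, and \cite{gmf:67} applies. Suppose that $K^{(\omega)}$ is non-empty. If $K$ is uncountable, it contains a Cantor set. If $K$ is countable, it is homeomorphic to $[0,\alpha]$ for some $\alpha\geqslant\omega^\omega$. In either case $K$ contains a copy of $[0,\omega^\omega]$, and Theorem \ref{general} provides the ideals. There can be no more than $2^{\cont}$ closed ideals, because $C(K)$ is separable.
\end{proof}

\section{Weakly compact operators and operators on $L_1$}\label{lone}

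The ideals in \cite{jps:20} come from sets of characters on which the $L_p$- and $L_2$-norms are equivalent. They are distinguished by the exponent $p$, and this accounts for their number. We use the same kind of moment estimate, but allow the exponent to grow from one finite set of characters to the next. The $n^{\rm th}$ set is large compared with the group that carries it. At its scale, the later sets are indistinguishable from independent signs.\medskip

Let $1\leqslant D<d$, and let $G(d,D)$ be the additive group of polynomial functions $P\colon\F_2^d\to\F_2$ of degree at most $D$. By counting monomials, we see that $\log_2|G(d,D)|\leqslant(d+1)^D$. Each $x\in\F_2^d$ defines a character
\[
w_x(P)\;=\;(-1)^{P(x)}.
\]
These characters separate the points of $G(d,D)$, so they generate its dual group. Given at most $D+1$ distinct points of $\F_2^d$, some product of at most $D$ affine functions equals $1$ at the first point and $0$ at the others. Therefore
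\begin{equation}\label{indep}
\text{a non-empty product of at most $D+1$ distinct $w_x$ has mean zero.}
\end{equation}

We choose parameters $D_n$ and $d_n$ recursively, writing
\[
G_n=G(d_n,D_n),\qquad N_n=2^{d_n},\qquad p_n=2(d_n+1)^{D_n},\qquad \Pi_n=\prod_{m<n}|G_m|.
\]
Let $D_1=1$. Given $D_n$, take $d_n\geqslant D_n+2$ large enough for the first of the following conditions to hold, and define $D_{n+1}$ by the second:
\begin{equation}\label{params}
\Pi_n\,p_n^{\,n}\;\leqslant\;N_n^{1/8},\qquad\qquad D_{n+1}\;=\;np_n.
\end{equation}
This is possible because $p_n$ is a polynomial in $d_n$. Note that $(D_n)$ is increasing, $p_n$ is even and $|G_n|\leqslant2^{p_n}$.\medskip

Let $G=\prod_nG_n$, with Haar probability measure $\mu$. We identify $L_1$ with $L_1(G,\mu)$, and likewise for $L_2$ and $L_\infty$. Put $\Lambda=\{(n,x):n\in\N,\ x\in\F_2^{d_n}\}$. For $(n,x)\in\Lambda$, let $w_{n,x}$ be the character $w_x$ of $G_n$, regarded as a function on $G$. These functions are orthonormal, and there are $N_n$ of them for each $n$.\medskip

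Every character of $G$ has the form $\chi=\prod_m\chi_m$, where $\chi_m$ is a character of $G_m$ and all but finitely many $\chi_m$ are trivial. Let $|\chi_m|$ be the least number of functions $w_{m,x}$ whose product is $\chi_m$. For $n,r\in\N$, let $H_{n,r}$ be the closed linear span in $L_2$ of those characters $\chi$ for which
\[
\chi_n=1\quad\text{and}\quad\sum_{m>n}|\chi_m|\leqslant r.
\]
No restriction is placed on $\chi_m$ when $m<n$.

\begin{lem}\label{moments}
If $r\leqslant n$ and $g\in H_{n,r}$, then $\n{g}_{p_n}\leqslant N_n^{1/8}\n{g}_2$.
\end{lem}

\begin{proof}
Write $p=p_n$. We may assume that $g$ is a finite linear combination of characters. Suppose first that $g$ depends only on the coordinates $m>n$. Then
\[
g\;=\;\sum_Ac_A\prod_{\lambda\in A}w_\lambda,\qquad\n{g}_2^2\;=\;\sum_Ac_A^2,
\]
where we have chosen one set $A$ for each character that occurs, and each $A$ consists of at most $r$ pairs $(m,x)$ with $m>n$. Every term in the expansion of $g^p$ is a multiple of a product of at most $pr\leqslant D_{n+1}$ of the $w_\lambda$. By \eqref{indep} and the independence of the coordinates of $G$, this product has mean $1$ if each factor occurs an even number of times, and mean $0$ otherwise. Thus $\int g^p\dmu$ does not change when we replace the $w_\lambda$ by independent random signs. Bonami's inequality \cite{bonami:70} states that a polynomial $u$ of degree at most $r$ in independent random signs satisfies $\n{u}_p\leqslant(p-1)^{r/2}\n{u}_2$. Hence $\n{g}_p\leqslant p^n\n{g}_2$.\medskip

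In general, $g$ is a sum of $\Pi_n$ mutually orthogonal terms, each the product of a character of $\prod_{m<n}G_m$ and a function of the kind just considered. So $\n{g}_p\leqslant\Pi_np^n\n{g}_2$, and we apply \eqref{params}.
\end{proof}

The next lemma says that no operator on $L_1$ can manufacture the $n^{\rm th}$ set of characters from $H_{n,r}$. We recall that a weakly compact subset of $L_1$ is uniformly integrable. In particular, this holds for the image of the unit ball of $L_2$ under any operator on $L_1$.

\begin{lem}\label{key}
Let $V\in\B(L_1)$ and $r\in\N$. Define
\[
s_n\;=\;\sup\bigg|\frac1{N_n}\sum_{x\in\F_2^{d_n}}\int w_{n,x}\,Vg_x\dmu\bigg|,
\]
where the supremum is taken over all families $(g_x)$ in the unit ball of $H_{n,r}$. Then $s_n\to0$.
\end{lem}

\begin{proof}
Fix $n\geqslant r$ and such a family, and write $N=N_n$ and $p=p_n$. For $P\in G_n$, let $\Omega_P$ be the set of points of $G$ whose $n^{\rm th}$ coordinate is $P$, and put
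\[
u_P\;=\;\frac1N\sum_xw_x(P)\,g_x\;\in\;H_{n,r}.
\]
By the orthonormality of the characters $w_x$ on $G_n$,
\[
\frac1{|G_n|}\sum_{P\in G_n}\n{u_P}_2^2\;=\;\frac1{N^2}\sum_x\n{g_x}_2^2\;\leqslant\;\frac1N.
\]
Let $Z=\{P\in G_n:\n{u_P}_2>N^{-1/4}\}$ and $\Omega=\bigcup_{P\in Z}\Omega_P$. Then $\mu(\Omega)\leqslant N^{-1/2}$. We split the integrals according to $\Omega$ and its complement.\medskip

The contribution of $\Omega$ is at most
\[
\delta_n\;=\;\sup\bigg\{\int_A|Vg|\dmu : \n{g}_2\leqslant1,\ \mu(A)\leqslant N_n^{-1/2}\bigg\},
\]
and $\delta_n\to0$ by uniform integrability.\medskip

The contribution of $G\setminus\Omega$ is
\[
\sum_{P\notin Z}\int_{\Omega_P}Vu_P\dmu\;=\;\sum_{P\notin Z}\int u_Pv_P\dmu,
\]
where $v_P=V^*\mathbf{1}_{\Omega_P}\in L_\infty$. The sets $\Omega_P$ are disjoint, so $\n{\sum_P\pm v_P}_\infty\leqslant\n{V}$ for all choices of signs. Hence $\sum_P|v_P|\leqslant\n{V}$ almost everywhere. By Lemma \ref{moments}, this contribution has modulus at most
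\[
\n{V}\int\max_{P\notin Z}|u_P|\dmu\;\leqslant\;\n{V}\bigg(\sum_{P\notin Z}\n{u_P}_p^p\bigg)^{1/p}\;\leqslant\;\n{V}\,|G_n|^{1/p}N^{1/8}N^{-1/4}.
\]
As $|G_n|^{1/p}\leqslant2$, we conclude that $s_n\leqslant\delta_n+2\n{V}N_n^{-1/8}$.
\end{proof}

Let $(b_\lambda)_{\lambda\in\Lambda}$ be the unit vector basis of $\ell_1(\Lambda)$. Given $S\colon\ell_1(\Lambda)\to L_1$, set
\[
\Phi_n(S)\;=\;\frac1{N_n}\sum_x\int w_{n,x}\,Sb_{n,x}\dmu.
\]
Each $\Phi_n$ is a linear functional of norm at most one. For a free ultrafilter $\U$, let $\mathscr{J}_\U$ be the class of all operators $T\colon X\to Y$ such that
\[
\lim_{n\to\U}\Phi_n(VTU)=0\quad\text{for all }U\colon\ell_1(\Lambda)\to X\text{ and }V\colon Y\to L_1.
\]
This is a closed operator ideal. For $B\subseteq\N$, define $J_B\colon\ell_1(\Lambda)\to L_1$ by $J_Bb_{n,x}=w_{n,x}$ if $n\in B$, and $J_Bb_{n,x}=0$ otherwise. It factors through $L_2$, so it is weakly compact.

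\begin{prop}\label{small}
We have $J_B\in\mathscr{J}_\U$ if and only if $B\notin\U$.
\end{prop}

\begin{proof}
If $n\in B$, then $\Phi_n(J_B)=1$. So $J_B\notin\mathscr{J}_\U$ when $B\in\U$. Now take $U\in\B(\ell_1(\Lambda))$ and $V\in\B(L_1)$. If $n\notin B$, then each function $J_BUb_{n,x}$ belongs to $H_{n,1}$ and has $L_2$-norm at most $\n{U}$. Thus $|\Phi_n(VJ_BU)|\leqslant\n{U}s_n$, with $s_n$ as in Lemma \ref{key}. It follows that $J_B\in\mathscr{J}_\U$ when $\N\setminus B\in\U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Every separable Banach space embeds in $C[0,1]$, so there are isomorphic embeddings $\iota\colon C(G)\to X$ and $\kappa\colon c_0(\Lambda)\to X$. Since $L_\infty$ is injective, there is an operator $Q\colon X\to L_\infty$ such that $Q\iota f=f$ for all $f\in C(G)$. Define $R_B\colon L_\infty\to c_0(\Lambda)$ by
\[
(R_Bf)(n,x)\;=\;\begin{cases}\int fw_{n,x}\dmu&\text{if }n\in B,\\0&\text{if }n\notin B.\end{cases}
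\]
By Bessel's inequality, $R_B$ is well defined and factors through $L_2$. Hence $S_B=\kappa R_BQ$ is a weakly compact operator on $X$.\medskip

We claim that $S_B^*$ and $J_B$ factor through each other. If $\gamma\colon L_1\to L_\infty^*$ is the canonical embedding, then $R_B^*=\gamma J_B$, and so $S_B^*=Q^*\gamma J_B\kappa^*$. For the converse, note that $\kappa^*$ maps $X^*$ onto $\ell_1(\Lambda)$, and therefore has a bounded linear right inverse $\rho$. The operator $\iota^*Q^*\gamma\colon L_1\to C(G)^*$ sends $g$ to the measure $g\dmu$. It has a left inverse $\alpha$, which assigns to a measure the density of its absolutely continuous part. Thus $J_B=\alpha\iota^*S_B^*\rho$, as claimed.\medskip

The weakly compact operators $T$ on $X$ such that $T^*\in\mathscr{J}_\U$ form a closed ideal of $\B(X)$. By Proposition \ref{small}, this ideal contains $S_B$ if and only if $B\notin\U$. Now apply Lemma \ref{count}. Finally, a compact space $K$ that is not scattered maps continuously onto $[0,1]$ (see \cite{semadeni:71}), so $C(K)$ contains $C[0,1]$. This includes $\ell_\infty=C(\beta\N)$.
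\end{proof}

To get past the Dunford--Pettis operators on $L_1$, we replace $J_B$ by a convolution operator. It must retain a fixed proportion of each $w_{n,x}$ with $n\in B$, while damping long products of these characters. For independent signs, convolution with a biased coin would do. Its analogue on $G(d,D)$ is the noise operator of the `short code' of Barak, Gopalan, H\aa stad, Meka, Raghavendra and Steurer \cite{short:15}. Lemma \ref{noise} below is essentially theirs. It rests on the following theorem of Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman.

\begin{thm}[{\cite{bkssz:10}}]\label{testing}
There is an absolute constant $c>0$ with the following property. Let $1\leqslant e<d$, and let $f\colon\F_2^d\to\F_2$ differ from every polynomial of degree at most $e$ in at least $\ell$ points. If $Y$ is a uniformly distributed affine subspace of $\F_2^d$ of dimension $e+1$, then $\sum_{x\in Y}f(x)=1$ with probability at least $c\min\{1,2^{e-d}\ell\}$.
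\end{thm}

\begin{lem}\label{noise}
There are a constant $\theta>0$ and probability measures $\nu_m$ on $G_m$, $m\in\N$, such that $\widehat{\nu}_m(w_x)=\exp(-1)$ for all $x\in\F_2^{d_m}$, and
\[
0\;<\;\widehat{\nu}_m(\chi)\;\leqslant\;\exp\big(-\theta\min\{D_m,|\chi|\}\big)
\]
for every character $\chi$ of $G_m$.
\end{lem}

\begin{proof}
We drop the index $m$. Let $Y$ be a uniformly distributed affine subspace of $\F_2^d$ of codimension $D$. Its indicator function is a product of $D$ affine functions, so it belongs to $G(d,D)$. Let $\nu$ be the distribution of a sum of independent copies of this random element, the number of terms being an independent Poisson variable with mean $2^{D-1}$.\medskip

Write $\chi=\prod_{x\in A}w_x$, and let $\tau$ be the probability that $|A\cap Y|$ is odd. The mean of $\chi(\mathbf{1}_Y)$ is $1-2\tau$, whence $\widehat{\nu}(\chi)=\exp(-2^D\tau)$. If $A$ is a singleton, then $\tau=2^{-D}$, which gives the first assertion.\medskip

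Put $e=d-D-1$. If $f$ is a polynomial of degree at most $e$ and $P\in G(d,D)$, then $fP$ has degree less than $d$, so $\sum_xf(x)P(x)=0$. Hence $\chi$ is also the product of the $w_x$ over those points $x$ at which $\mathbf{1}_A$ and $f$ differ. There are therefore at least $|\chi|$ such points. By Theorem \ref{testing}, $\tau\geqslant c\min\{1,2^{-D-1}|\chi|\}$, and we may take $\theta=c/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
As $L_1$ is separable, there are at most $2^{\cont}$ closed ideals. The space $L_1$ contains a complemented copy of $\ell_1(\Lambda)$. Composing $J_B$ with a projection onto this copy, we obtain a weakly compact operator on $L_1$ that factors through $J_B$, and through which $J_B$ factors. By Proposition \ref{small} and Lemma \ref{count}, the weakly compact members of the classes $\mathscr{J}_\U$ give $2^{\cont}$ closed ideals of $\B(L_1)$.\medskip

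For the second family of ideals, define functionals of norm at most one on $\B(L_1)$ by
\[
\Psi_n(S)\;=\;\frac1{N_n}\sum_x\int w_{n,x}\,Sw_{n,x}\dmu.
\]
Let $\mathscr{M}_\U$ be the closed ideal of all $T\in\B(L_1)$ such that $\lim_{n\to\U}\Psi_n(VTU)=0$ for all $U,V\in\B(L_1)$. The functions $w_{n,x}$, in any enumeration, form a weakly null sequence. So if $T$ is Dunford--Pettis, then $\max_x\n{VTUw_{n,x}}_1\to0$ as $n\to\infty$, and $T\in\mathscr{M}_\U$.\medskip

Given $B\subseteq\N$, consider the product measure on $G$ whose $m^{\rm th}$ factor is $\nu_m$ if $m\in B$, and Haar measure otherwise. Let $C_B$ be the operator of convolution with this measure. It is a contraction on both $L_1$ and $L_2$, and every character is an eigenvector of it. By Lemma \ref{count}, it remains to show that $C_B\in\mathscr{M}_\U$ if and only if $B\notin\U$. If $n\in B$, then $\Psi_n(C_B)=\exp(-1)$, which deals with the case $B\in\U$.\medskip

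Suppose that $n\notin B$ and $r\leqslant n$, and let $\chi$ be a character not in $H_{n,r}$. If $\chi_n\neq1$, then $C_B\chi=0$. Otherwise $\sum_{m>n}|\chi_m|>r$. Since $D_m\geqslant r$ for $m>n$, this gives $\sum_{m>n}\min\{D_m,|\chi_m|\}\geqslant r$. By Lemma \ref{noise}, the eigenvalue of $\chi$ lies between $0$ and $\exp(-\theta r)$. Consequently,
\begin{equation}\label{spectral}
\operatorname{dist}_{L_2}(C_Bf,H_{n,r})\;\leqslant\;\exp(-\theta r)\n{f}_2\qquad(f\in L_2).
\end{equation}

Now fix $U,V\in\B(L_1)$ of norm at most one, and $\varepsilon>0$. The functions $Uw_{n,x}$ are uniformly integrable. So there are a constant $R$ and functions $f_{n,x}$, $(n,x)\in\Lambda$, such that
\[
\n{f_{n,x}}_\infty\leqslant R\quad\text{and}\quad\n{Uw_{n,x}-f_{n,x}}_1\leqslant\varepsilon.
\]
Choose $r$ with $R\exp(-\theta r)\leqslant\varepsilon$. For $n\geqslant r$ with $n\notin B$, let $g_{n,x}$ be the orthogonal projection of $C_Bf_{n,x}$ onto $H_{n,r}$. Then $\n{g_{n,x}}_2\leqslant R$ and, by \eqref{spectral}, $\n{C_BUw_{n,x}-g_{n,x}}_1\leqslant2\varepsilon$. It follows that
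\[
|\Psi_n(VC_BU)|\;\leqslant\;Rs_n+2\varepsilon,
\]
where $s_n$ is as in Lemma \ref{key}. If $B\notin\U$, that lemma yields $\lim_{n\to\U}|\Psi_n(VC_BU)|\leqslant2\varepsilon$. Since $\varepsilon$ was arbitrary, $C_B\in\mathscr{M}_\U$.
\end{proof}

\section{Further observations}\label{further}

The operators of Section \ref{main1proof} show that, on $C[0,\omega^\omega]$, there is room between factoring through $c_0$ and generating the whole algebra.

\begin{example}
There is an operator on $C[0,\omega^\omega]$ that is not a norm limit of operators factoring through $c_0$, and through which the identity on $C[0,\omega^\omega]$ does not factor.
\end{example}

\begin{proof}
Let $B$ be the set of even numbers, and transfer $T_B$ to $C[0,\omega^\omega]$ as in the proof of Theorem \ref{general}. If $B\in\U$, the resulting operator lies outside $\mathscr{I}_\U$, which contains all limits of operators factoring through $c_0$. If $B\notin\U$, it lies in $\mathscr{I}_\U$, which does not contain the identity on $C[0,\omega^\omega]$.
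\end{proof}

Theorem \ref{main1} extends to one of the main classes considered in \cite{ks:15}. Recall that a compact space is \emph{Corson} if it embeds in the set of countably supported elements of some $\mathbb{R}^\Gamma$. Such a space has countable tightness, and its separable subspaces are metrizable.

\begin{cor}\label{corson}
Let $K$ be a Corson compact space. If $K^{(\omega)}$ is non-empty, then $\B(C(K))$ has at least $2^{\cont}$ closed ideals. If $K^{(\omega)}$ is empty and $K$ has weight $\aleph_n$, where $0\leqslant n<\omega$, then $\B(C(K))$ has exactly $n+3$ closed ideals.
\end{cor}

\begin{proof}
We claim that, for each finite $j$ and each $t\in K^{(j)}$, there is a closed separable set $L\subseteq K$ such that $t\in L^{(j)}$. This is trivial for $j=0$. If $t\in K^{(j+1)}$, then by countable tightness $t$ lies in the closure of a countable set $A\subseteq K^{(j)}\setminus\{t\}$. We take $L$ to be the closure of the union of the sets already associated with the points of $A$. This proves the claim.\medskip

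If $t\in K^{(\omega)}$, we apply the claim for every $j$ and take the closure of the union. The result is a closed separable, hence metrizable, set $L$ with $t\in L^{(\omega)}$. Thus $K$ contains a copy of $[0,\omega^\omega]$, and Theorem \ref{general} applies.\medskip

The second assertion combines known results. A scattered Corson compact space is Eberlein \cite{alster:79}. If an Eberlein compact space $K$ has finite height and weight $\aleph_n$, then $C(K)$ is isomorphic to $c_0(\Gamma)$, where $|\Gamma|=\aleph_n$ \cite{gkl:00}. By \cite{daws:06}, the non-zero proper closed ideals of $\B(c_0(\Gamma))$ are the $n+1$ ideals of $\aleph_j$-compact operators, $0\leqslant j\leqslant n$.
\end{proof}

For an arbitrary compact space $K$, Theorems \ref{main2} and \ref{general} show that $\B(C(K))$ can have fewer than $2^{\cont}$ closed ideals only if $K$ is scattered and contains no copy of $[0,\omega^\omega]$. Non-metrizable spaces of this kind can have very few: there is a Mr\'owka space $K$ for which $\B(C(K))$ has exactly four closed ideals \cite{kk:14,kol:21}. That space has finite height. We do not know whether there is a compact space $K$ with $K^{(\omega)}$ non-empty, such that $\B(C(K))$ has fewer than $2^{\cont}$ closed ideals.

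\begin{thebibliography}{99}

\bibitem{alspach:81} D.\ E.\ Alspach, \emph{$C(K)$ norming subsets of $C[0,1]$}, Studia Math.\ \textbf{70} (1981), 27--61.

\bibitem{alster:79} K.\ Alster, \emph{Some remarks on Eberlein compacts}, Fund.\ Math.\ \textbf{104} (1979), 43--46.

\bibitem{short:15} B.\ Barak, P.\ Gopalan, J.\ H\aa stad, R.\ Meka, P.\ Raghavendra and D.\ Steurer, \emph{Making the long code shorter}, SIAM J.\ Comput.\ \textbf{44} (2015), 1287--1324.

\bibitem{bp:60} C.\ Bessaga and A.\ Pe\l czy\'nski, \emph{Spaces of continuous functions (IV)}, Studia Math.\ \textbf{19} (1960), 53--62.

\bibitem{bkssz:10} A.\ Bhattacharyya, S.\ Kopparty, G.\ Schoenebeck, M.\ Sudan and D.\ Zuckerman, \emph{Optimal testing of Reed--Muller codes}, Proc.\ 51st IEEE Symposium on Foundations of Computer Science (2010), 488--497.

\bibitem{bonami:70} A.\ Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann.\ Inst.\ Fourier (Grenoble) \textbf{20} (1970), 335--402.

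\bibitem{brooker:12} P.\ A.\ H.\ Brooker, \emph{Asplund operators and the Szlenk index}, J.\ Operator Theory \textbf{68} (2012), 405--442.

\bibitem{causey:18} R.\ M.\ Causey, \emph{Power type asymptotically uniformly smooth and asymptotically uniformly flat norms}, Positivity \textbf{22} (2018), 1197--1221.

\bibitem{daws:06} M.\ Daws, \emph{Closed ideals in the Banach algebra of operators on classical non-separable spaces}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ \textbf{140} (2006), 317--332.

\bibitem{fsz:21} D.\ Freeman, Th.\ Schlumprecht and A.\ Zs\'ak, \emph{Banach spaces for which the space of operators has $2^{\cont}$ closed ideals}, Forum Math.\ Sigma \textbf{9} (2021), e27.

\bibitem{gkl:00} G.\ Godefroy, N.\ J.\ Kalton and G.\ Lancien, \emph{Subspaces of $c_0(\N)$ and Lipschitz isomorphisms}, Geom.\ Funct.\ Anal.\ \textbf{10} (2000), 798--820.

\bibitem{gmf:67} I.\ C.\ Gohberg, A.\ S.\ Markus and I.\ A.\ Feldman, \emph{Normally solvable operators and ideals associated with them}, Amer.\ Math.\ Soc.\ Transl.\ \textbf{61} (1967), 63--84.

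\bibitem{hkk:14} K.\ P.\ Hart, T.\ Kania and T.\ Kochanek, \emph{A chain condition for operators from $C(K)$-spaces}, Q.\ J.\ Math.\ \textbf{65} (2014), 703--715.

\bibitem{jps:20} W.\ B.\ Johnson, G.\ Pisier and G.\ Schechtman, \emph{Ideals in $L(L_1)$}, Math.\ Ann.\ \textbf{376} (2020), 693--705.

\bibitem{js:21} W.\ B.\ Johnson and G.\ Schechtman, \emph{The number of closed ideals in $L(L_p)$}, Acta Math.\ \textbf{227} (2021), 103--113.

\bibitem{kk:14} T.\ Kania and T.\ Kochanek, \emph{The ideal of weakly compactly generated operators acting on a Banach space}, J.\ Operator Theory \textbf{71} (2014), 455--477.

\bibitem{kl:12} T.\ Kania and N.\ J.\ Laustsen, \emph{Uniqueness of the maximal ideal of the Banach algebra of bounded operators on $C([0,\omega_1])$}, J.\ Funct.\ Anal.\ \textbf{262} (2012), 4831--4850.

\bibitem{ks:15} T.\ Kania and R.\ J.\ Smith, \emph{Chains of functions in $C(K)$-spaces}, J.\ Aust.\ Math.\ Soc.\ \textbf{99} (2015), 350--363.

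\bibitem{kol:21} P.\ Koszmider and N.\ J.\ Laustsen, \emph{A Banach space induced by an almost disjoint family, admitting only few operators and decompositions}, Adv.\ Math.\ \textbf{381} (2021), 107613.

\bibitem{pel:65} A.\ Pe\l czy\'nski, \emph{On strictly singular and strictly cosingular operators I}, Bull.\ Acad.\ Polon.\ Sci.\ S\'er.\ Sci.\ Math.\ Astronom.\ Phys.\ \textbf{13} (1965), 31--36.

\bibitem{pel:68} A.\ Pe\l czy\'nski, \emph{Linear extensions, linear averagings, and their applications to linear topological classification of spaces of continuous functions}, Dissertationes Math.\ \textbf{58} (1968).

\bibitem{pietsch:78} A.\ Pietsch, \emph{Operator Ideals}, VEB Deutscher Verlag der Wissenschaften, Berlin, 1978.

\bibitem{semadeni:71} Z.\ Semadeni, \emph{Banach Spaces of Continuous Functions, Vol.\ I}, PWN, Warsaw, 1971.

\end{thebibliography}

\end{document}
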